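\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=13.5cm,textheight=21cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\n}[1]{\mathcal{#1}}
\newcommand{\s}[1]{\mathscr{#1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Flb}{\overline{\mathrm{Fl}}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\GSp}{GSp}

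\title{A Borel--Weil--Bott theorem\\ for perfectoid Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the integral coherent cohomology of perfectoid Shimura varieties of Hodge type. For any vector bundle on the mod $p$ flag variety, we show that the top degree of cuspidal cohomology and the bottom degree of non-cuspidal cohomology are given exactly by Frobenius amplitudes. We deduce a Borel--Weil--Bott theorem for automorphic vector bundles at infinite level. We also prove that holomorphic cusp forms of canonical weight almost surject onto the middle degree completed cohomology with compact support.
\end{abstract}

\section*{Introduction}

Let $p$ be a prime, let $C=\bb{C}_p$, and let $\n{O}_C$ be its ring of integers. All $\n{O}_C$-modules are regarded as almost modules with respect to the maximal ideal. The words \emph{zero}, \emph{injective} and \emph{surjective} have this meaning when applied to them.

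Consider a Shimura variety of Hodge type, with group $G$, dimension $d\geq 1$ and a sufficiently small tame level $K^p$. Nothing is assumed about $G$ at $p$. By the work of Scholze \cite{Sch15} and Caraiani--Scholze \cite{CS17}, its compactification at infinite level is a perfectoid space $\n{X}$, and the automorphic vector bundles are pulled back from a flag variety along the Hodge--Tate period map $\pi$. We let $\Fl$ be the Chevalley model of this flag variety over $\bb{Z}_p$, $\Flb$ its special fiber, and $\n{K}$ its canonical bundle.

A vector bundle $E$ on $\Fl$ or on $\Flb$ gives an $\s{O}^+_{\n{X}}$-module $\pi^*E$. It has two kinds of cohomology, $\HH^i_{\cusp}(\n{X},E)$ and $\HH^i_{\can}(\n{X},E)$, according to whether or not we impose vanishing at the boundary; see Definition \ref{DefCoh}. They coincide if the Shimura variety is compact. For trivial $E$ they compute Emerton's completed cohomology groups $\widetilde{\HH}^i_c$ and $\widetilde{\HH}^i$, tensored with $\n{O}_C$.

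For the modular curve, Rodr\'iguez Camargo \cite{RC20} proved that the integral cohomology of $\omega^k$ at infinite level sits in degree $0$ if $k>0$ and in degree $1$ if $k<0$. He observed that, as a result, the perfectoid forms of weight $2$ surject onto completed cohomology. His proof computes the dualizing sheaves of the Katz--Mazur models, and then uses Frobenius to reach weight $1$. Such models are not available in general.

In higher dimension, the vanishing of completed cohomology above degree $d$ is known \cite{Sch15,HJ23,RC22,He24}. Lan and Pan \cite{LP26} used Bhatt's almost Kodaira vanishing theorem to treat anti-ample line bundles below degree $d$, and applied this to locally analytic completed cohomology. We are not aware of a corresponding theorem for ample line bundles, or for general automorphic vector bundles.

Our first result applies to every vector bundle and every prime. Let $\Fr$ be the absolute Frobenius of $\Flb$. Following Arapura \cite{Ara04}, the \emph{Frobenius amplitude} $\phi(E)$ of a vector bundle $E$ on $\Flb$ is the least $t\geq 0$ such that, for each coherent sheaf $\n{G}$, one has $\HH^i(\Flb,\Fr^{r*}E\otimes \n{G})=0$ for $i>t$ and $r\gg 0$.

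\begin{theo}\label{TheoA}
Let $E$ be a non-zero vector bundle on $\Flb$.
\begin{enumerate}
\item The largest $i$ with $\HH^i_{\cusp}(\n{X},E)\neq 0$ is $\phi(E)$.
\item The smallest $i$ with $\HH^i_{\can}(\n{X},E)\neq 0$ is $d-\phi(E^\vee)$. It is also the smallest degree in which $E$ has cohomology on the perfection of $\Flb$.
\end{enumerate}
\end{theo}

These two degrees therefore depend only on the compact dual in characteristic $p$. In particular, ample line bundles have no higher cuspidal cohomology. For instance, perfectoid Siegel cusp forms mod $p$ of weight $1$ almost lift to characteristic $0$, in every genus.

We next make the range explicit for irreducible automorphic bundles. Let $\Phi_n$ be the set of positive non-compact roots, $\rho_n$ its half sum, $\rho$ the half sum of all positive roots, and $h$ the largest Coxeter number of a simple factor. A weight $\kappa$ which is dominant for the Levi subgroup defines a bundle $\n{W}_\kappa$ on $\Fl$. Let $\|\kappa\|$ be the maximum of $|\langle\kappa,\alpha^\vee\rangle|$ over all roots, and put
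\begin{align*}
a(\kappa)&=\#\{\alpha\in\Phi_n:\langle\kappa+\rho,\alpha^\vee\rangle\leq 0\},\\
b(\kappa)&=\#\{\alpha\in\Phi_n:\langle\kappa+\rho-2\rho_n,\alpha^\vee\rangle<0\}.
\end{align*}

\begin{theo}\label{TheoB}
Consider the groups
\begin{equation}\label{eqGroups}
\HH^i_{\cusp}(\n{X},\n{W}_\kappa)\ \text{ for } i>b(\kappa),\qquad \HH^i_{\can}(\n{X},\n{W}_\kappa)\ \text{ for } i<a(\kappa).
\end{equation}
\begin{enumerate}
\item If $p\geq h-1+\|\kappa\|$ they vanish, and the same holds for $\n{W}_\kappa/p^s$ for all $s$. If $b(\kappa)=0$, the condition $p\geq h-1$ suffices for the cuspidal groups.
\item Let $p$ be arbitrary. Suppose that $|\langle\kappa,\alpha^\vee\rangle|\geq 4d$ for all $\alpha\in\Phi_n$, or that $\Fl$ is a projective space. Then the groups \eqref{eqGroups} are killed by a power of $p$ which is independent of $K^p$.
\item Let $p$ be arbitrary. If $\kappa+\rho-2\rho_n$ is regular, then $\HH^{b(\kappa)}_{\cusp}(\n{X},\n{W}_\kappa)[\frac1p]\neq 0$. If $\kappa+\rho$ is regular, then $\HH^{a(\kappa)}_{\can}(\n{X},\n{W}_\kappa)[\frac1p]\neq 0$.
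\end{enumerate}
\end{theo}

One has $a(\kappa)=b(\kappa)$ outside a bounded neighbourhood of the non-compact walls. For the modular curve this is exactly the condition $k\neq 0$. If $a(\kappa)=b(\kappa)$ and the Shimura variety is compact, then in case (1) the cohomology is concentrated in one degree, is torsion free, and commutes with reduction mod $p^s$. Some condition on $p$ is necessary for this, even far from the walls; see Example \ref{ExTorsion}. We do not know whether the groups \eqref{eqGroups} are torsion for all $p$ and all $\kappa$.

The non-vanishing statements come from a comparison with completed cohomology. Let $\tau$ be a generator of $\HH^d(\Fl,\n{K})$. The pullback of $\n{K}^{-1}$ is the automorphic line bundle of canonical weight, which is $\omega^{g+1}$ for the Siegel variety of genus $g$.

\begin{theo}\label{TheoC}
Let $p$ be arbitrary.
\begin{enumerate}
\item The cup product with $\tau$ is a surjection
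\[
\HH^0_{\cusp}(\n{X},\n{K}^{-1})\longrightarrow \widetilde{\HH}^d_c\widehat{\otimes}_{\bb{Z}_p}\n{O}_C.
\]
\item Let $k$ be $\bb{F}_p$ or $\bb{Q}_p$, and let $E$ be a vector bundle on $\Fl_k$. For every $i$, cup products give a surjection and an injection
\begin{gather*}
\HH^i_{\cusp}(\n{X},E)\twoheadrightarrow \HH^i(\Fl_k,E\otimes\n{K})\otimes_{\bb{Z}_p}(\widetilde{\HH}^d_c\widehat{\otimes}\n{O}_C),\\
\HH^i(\Fl_k,E)\otimes_{\bb{Z}_p}(\widetilde{\HH}^0\widehat{\otimes}\n{O}_C)\hookrightarrow \HH^i_{\can}(\n{X},E).
\end{gather*}
\end{enumerate}
These maps commute with the Hecke operators away from $p$.
\end{theo}

At finite level, the Hodge--Tate decomposition shares the middle degree cohomology among the members of a discrete series packet. At infinite level, the coherent cohomology attached to any one member already surjects onto all of $\widetilde{\HH}^d_c\widehat{\otimes}C$.

The proofs have three steps.
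\begin{itemize}
\item Modulo $p$, multiplication by a Hodge--Tate period is supported inside an affinoid perfectoid. It therefore kills higher cohomology. This gives the vanishing for positive powers of $\omega$, without any dualizing sheaf. For negative powers we use Bhatt's theorem.
\item As in \cite{RC20}, the range of cohomology is unchanged by Frobenius pullback. A resolution of the diagonal, used as in \cite{Tot13}, then gives the bounds in terms of $\phi$.
\item The global $F$-regularity of $\Flb$ shows that the single class $\tau$ detects everything in top degree. This gives Theorem \ref{TheoC} and the sharpness of the bounds.
\end{itemize}

The paper is organized as follows. Section \ref{SecRecall} collects the facts we need on perfectoid Shimura varieties. In Section \ref{SecLine} we treat the powers of $\omega$. Section \ref{SecFlag} concerns only the flag variety and its Frobenius. The three theorems are proved in Section \ref{SecMain}.

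\section{A review of perfectoid Shimura varieties}\label{SecRecall}

\subsection*{The period map}

Fix a symplectic embedding $G\subset\GSp_{2g}$. We assume that $K^p$ lies in the principal congruence subgroup of some level $N\geq 3$ prime to $p$. Let $K_0\subset G(\bb{Q}_p)$ be a small uniform open subgroup, and let $(K_n)$ be a decreasing basis of open normal subgroups. Let $Y_n$ be the Shimura variety of level $K^pK_n$ over $C$. We let $j_n\colon Y_n\to X_n$ be the compactification of \cite[\S IV.1]{Sch15}. It is reduced and projective, and its normalization is the minimal compactification. The associated adic space is $\n{X}_n$, and $\omega$ is the Hodge line bundle.

Let $\mathbf{G}$ be the simply connected Chevalley group over $\bb{Z}_p$ with the same roots as $G_C$. We fix an identification of the Hodge--Tate flag variety of $G$ with $\Fl_C$, where $\Fl=\mathbf{G}/\mathbf{P}$ and $\mathbf{P}$ contains the negative Borel subgroup. Any choice is allowed. Let $\mathbf{M}$ be the Levi subgroup of $\mathbf{P}$, so that $\Phi_n$ consists of the positive roots outside $\mathbf{M}$. Since the Hodge cocharacter is minuscule, the unipotent group with roots $\Phi_n$ is $\bb{G}_a^d$.

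\begin{prop}[Scholze, Caraiani--Scholze]\label{PropScholze}
\
\begin{enumerate}
\item There is a perfectoid space $\n{X}\sim\varprojlim_n\n{X}_n$, with a map $\pi\colon\n{X}\to\Fl_C^{\mathrm{ad}}$ which is invariant under the Hecke correspondences away from $p$. One has $\omega=\pi^*\s{O}(1)_C$ for an ample line bundle $\s{O}(1)$ on $\Fl$.
\item There are sections $t_1,\dots,t_m$ of $\omega$ on $\n{X}$, without common zero, with the following property. For $1\leq e\leq m$ and $c\in\{0,1\}$, the open set
\[
\n{U}_{e,c}=\{|t_{e'}|\leq|p^{-c}t_e|\text{ for all }e'\}
\]
is affinoid perfectoid. It is the preimage of an affinoid of $\n{X}_n$ for $n\gg 0$, and the functions of finite level are dense in its ring of functions. The boundary $\n{Z}\subset\n{U}_{e,c}$ is strongly Zariski closed: it is affinoid perfectoid and $\s{O}^+(\n{U}_{e,c})\to\s{O}^+(\n{Z})$ is surjective.
\end{enumerate}
\end{prop}

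\begin{proof}
The space $\n{X}$ and its map to the Siegel flag variety are given by \cite[Theo. IV.1.1]{Sch15}. Away from the boundary this map factors through $\Fl_C^{\mathrm{ad}}$ by \cite[Theo. 2.1.3]{CS17}. It does so everywhere, since the boundary is nowhere dense and $\n{X}$ is reduced.

Take for the $t_e$ the $2^g$ principal Pl\"ucker coordinates. For $c=0$, part (2) is contained in \cite[Theo. IV.1.1]{Sch15}, and $\n{U}_{e,0}$ is the preimage of the unit polydisc in the big cell $\{t_e\neq 0\}$. Apply the same theorem to the conjugates of the symplectic embedding by diagonal elements of $\GSp_{2g}(\bb{Z}[\frac1p])$. We obtain the same properties for arbitrarily large polydiscs in this cell. The set $\n{U}_{e,1}$ is a rational subset of the preimage of such a polydisc, and the properties pass to rational subsets.
\end{proof}

For an $\mathbf{M}$-dominant weight $\kappa$, let $\nabla(\kappa)$ be the dual Weyl module of $\mathbf{M}$ of highest weight $\kappa$. We write $\n{W}(S)$ for the homogeneous bundle attached to an $\mathbf{M}$-module $S$, and put $\n{W}_\kappa=\n{W}(\nabla(\kappa))$. Thus $\n{K}=\n{W}_{-2\rho_n}$. By \cite[Theo. 2.1.3]{CS17}, the irreducible automorphic vector bundles become the $\pi^*\n{W}_{\kappa,C}$ at infinite level.

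\subsection*{Cohomology with coefficients}

All sheaves on $\n{X}$ are taken on the \'etale site. Let $u_n\colon\n{X}_{\mathrm{et}}\to X_{n,\mathrm{et}}$ be the projection, and set
\[
\Lambda_{\cusp,s}=u_0^*j_{0!}\bb{Z}/p^s,\qquad \Lambda_{\can,s}=\varinjlim_n u_n^*\mathrm{R}j_{n*}\bb{Z}/p^s.
\]

\begin{definition}\label{DefCoh}
For $?\in\{\cusp,\can\}$ and a complex of $\s{O}^+_{\n{X}}$-modules $\s{M}$, we put
\[
\RG_?(\s{M})=\mathrm{R}\varprojlim_s\RG(\n{X}_{\mathrm{et}},\Lambda_{?,s}\otimes^{\mathrm{L}}_{\bb{Z}_p}\s{M}).
\]
Specialization turns $\pi$ into a map of ringed sites $(\n{X}_{\mathrm{et}},\s{O}^+)\to\Fl$. For a perfect complex $E$ on $\Fl$, we let $\RG_?(\n{X},E)=\RG_?(\pi^*E)$, the pullback being derived.
\end{definition}

If $\s{M}$ is a sheaf killed by $p$, then $\RG_?(\s{M})$ is the cohomology of $\Lambda_{?,1}\otimes_{\bb{F}_p}\s{M}$. A perfect complex on $\Flb$ is viewed as one on $\Fl$. In this way a vector bundle on $\Flb$ gives a locally free $\s{O}^+/p$-module. For a perfect complex on $\Fl_{\bb{Q}_p}$, we choose an extension to $\Fl$ and invert $p$ in its cohomology. The result does not depend on the extension.

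\begin{prop}\label{PropBasic}
\
\begin{enumerate}
\item Let $0<\epsilon\leq 1$ be rational, and let $\s{M}$ be an $\s{O}^+/p^\epsilon$-module which is finite free locally for the analytic topology. Then $\HH^i_{\cusp}(\s{M})=0$ for $i>d$.
\item One has $\HH^d_{\cusp}(\n{X},\s{O})=\widetilde{\HH}^d_c\widehat{\otimes}\n{O}_C$ and $\HH^0_{\can}(\n{X},\s{O})=\widetilde{\HH}^0\widehat{\otimes}\n{O}_C$, and likewise mod $p$.
\item The groups $\widetilde{\HH}^d_c[\frac1p]$ and $\widetilde{\HH}^d_c/p$ are non-zero.
\end{enumerate}
\end{prop}

\begin{proof}
The sheaf $\Lambda_{\cusp,1}\otimes\s{O}^+/p^\epsilon$ is acyclic on the rational subsets of the $\n{U}_{e,0}$, and $|\n{X}|$ has cohomological dimension at most $d$; see the proofs of \cite[Theo. IV.2.1, Cor. IV.2.2]{Sch15}. This gives (1).

Part (2) is the primitive comparison theorem for constructible sheaves \cite[Theo. 3.13]{Sch13}, as in \cite[Theo. IV.2.1]{Sch15}. No $\mathrm{R}^1\varprojlim$ occurs, since completed cohomology is admissible and so has bounded torsion. For the statement mod $p$, note that $\widetilde{\HH}^{d+1}_c=0$.

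For (3), let $r_i$ and $r_i^c$ be the ranks over $\bb{Z}_p[[K_0]]$ of the duals of $\widetilde{\HH}^i$ and $\widetilde{\HH}^i_c$. Poincar\'e duality gives $r_i^c=r_{2d-i}$, and $\sum(-1)^ir_i$ is the Euler characteristic of $Y_0$; see \cite[\S 1]{CE12}. Both ranks vanish for $i>d$ by \cite{Sch15,HJ23}. Hence $r_d^c=\pm\chi(Y_0)$, which is non-zero by Harder's Gauss--Bonnet formula \cite{Har71}.
\end{proof}

We will use the following form of Nakayama's lemma. Let $q$ be a power of $p$ and $A$ a derived $p$-complete complex of $\n{O}_C$-modules. If $A\otimes^{\mathrm{L}}\n{O}_C/p^{1/q}$ lies in $\mathrm{D}^{\leq t}$ (resp. $\mathrm{D}^{\geq t}$), then so do $A$ and all its reductions mod $p^s$.

\begin{lem}\label{LemFrob}
Let $E$ be a vector bundle on $\Flb$ and let $q=p^r$.
\begin{enumerate}
\item There is a Frobenius-semilinear isomorphism
\[
\HH^i_?(\pi^*E/p^{1/q})\cong\HH^i_?(\n{X},\Fr^{r*}E).
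\]
It carries the cup product with a cohomology class $x$ on $\Flb$ to the cup product with $\Fr^{r*}x$.
\item $\RG_{\cusp}(\n{X},E)\in\mathrm{D}^{\leq t}$ if and only if $\RG_{\cusp}(\n{X},\Fr^{r*}E)\in\mathrm{D}^{\leq t}$. The same holds for $\RG_{\can}$ and $\mathrm{D}^{\geq t}$.
\end{enumerate}
\end{lem}

\begin{proof}
The $q$-th power map $\s{O}^+/p^{1/q}\to\s{O}^+/p$ is an isomorphism of sheaves of rings lying over $\Fr^r$. This proves (1).

For (2), we compare $\s{M}=\pi^*E$ with $\s{M}/p^{1/q}$. The former is an iterated extension of copies of the latter. Conversely, $\s{M}/p^{1/q}$ has an infinite left resolution and an infinite right resolution by copies of $\s{M}$, whose maps are alternately $p^{1/q}$ and $p^{1-1/q}$. The syzygies have no cuspidal cohomology above degree $d$, and no cohomology of either kind in negative degrees. We conclude by shifting degrees.
\end{proof}

\section{Vanishing for powers of the Hodge bundle}\label{SecLine}

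A \emph{lattice} in $\omega^k$ is an invertible $\s{O}^+$-submodule which generates $\omega^k$. The bundle $\omega$ contains the two lattices
\[
\s{L}=\pi^*\s{O}(1),\qquad\s{S}=\sum_e t_e\s{O}^+.
\]
Both are generated by finitely many global sections. As $\n{X}$ is quasi-compact, each contains a $p$-power multiple of the other. The goal of this section is the following theorem.

\begin{theo}\label{TheoLine}
Let $k>0$. Then $\HH^i_{\cusp}(\s{L}^k/p)=0$ for $i>0$, and $\HH^i_{\can}(\s{L}^{-k}/p)=0$ for $i<d$.
\end{theo}

We first prove it with a bounded number of factors $\s{L}$ replaced by $\s{S}$, and then remove these factors using Frobenius.

\subsection*{Lattices on affinoid perfectoids}

\begin{lem}\label{LemLocal}
Let $\n{U}=\Spa(R,R^+)$ be affinoid perfectoid over $C$. Let $\n{Z}\subset\n{U}$ be strongly Zariski closed, and let $j$ be the inclusion of its complement. Let $f_1,\dots,f_l\in R$ generate the unit ideal, and put $\s{N}=\sum f_i\s{O}^+$. Then $j_!\bb{F}_p\otimes\s{N}/p$ has no higher cohomology on $\n{U}$.
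\end{lem}

\begin{proof}
We may assume that the $f_i$ lie in $R^+$, and that one of them is a power of $p$. By the approximation lemma \cite[Cor. 6.7]{Sch12}, we may then assume, without changing $\s{N}$, that $f_i=g_i^\sharp$ with $g_i\in R^{\flat+}$, one of the $g_i$ being a power of $p^\flat$. Consider the perfect $\bb{Z}[\frac1p]$-graded ring
\[
S=R^{\flat+}\big[(g_1T)^{1/p^\infty},\dots,(g_lT)^{1/p^\infty}\big]\subset R^\flat[T^{1/p^\infty}],
\]
and let $\s{C}^\bullet$ be its augmented \v{C}ech complex with respect to the elements $g_iT$.

We claim that the degree one part $\s{C}_1^\bullet$ is exact. A cocycle is defined over a graded subring $S'=A[(g_iT)^{1/p^n}]_{i}$, with $A\subset R^{\flat+}$ of finite type over $\bb{F}_p$. Its $r$-th Frobenius is a cocycle of degree $p^r$ over $S'$. For $r\gg 0$ this is a coboundary, by Serre's vanishing theorem. Since Frobenius is an automorphism of $\s{C}^\bullet$, the claim follows. The terms of $\s{C}_1^\bullet$ have no $p^\flat$-torsion, so $\s{C}_1^\bullet/p^\flat$ is also exact.

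Cover $\n{U}$ by the rational subsets on which $f_i$ generates $\s{N}$. By \cite[Lem. 6.4]{Sch12}, the value of $\s{O}^+/p=\s{O}^{\flat+}/p^\flat$ on the intersection indexed by a set $I$ is the reduction mod $p^\flat$ of the degree zero part of $S[\prod_{i\in I}(g_iT)^{-1}]$. The transition functions of $\s{N}/p$ are the $g_i/g_{i'}$. So the \v{C}ech complex of $\s{N}/p$ is $\s{C}_1^\bullet/p^\flat$ with its augmentation removed. As $\s{O}^+/p$ is acyclic on affinoid perfectoids, we get
\[
\RG(\n{U},\s{N}/p)=S_1/p^\flat .
\]

The same computation applies to $\n{Z}$. The module $S_1$ is spanned over $R^{\flat+}$ by monomials in the roots of the $g_iT$. Since $\n{Z}$ is strongly Zariski closed, $S_1/p^\flat$ surjects onto its analogue for $\n{Z}$. The lemma follows, because $j_!\bb{F}_p\otimes\s{N}/p$ is the kernel of the surjection from $\s{N}/p$ to its restriction to $\n{Z}$.
\end{proof}

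\subsection*{The positive powers}

\begin{prop}\label{PropPos}
Let $\s{N}$ be a lattice in a power of $\omega$ which is generated by finitely many global sections. Then $\HH^i_{\cusp}(\s{N}\otimes\s{S}^{dm}/p)=0$ for $i>0$.
\end{prop}

\begin{proof}
Write $\s{F}_k=\Lambda_{\cusp,1}\otimes(\s{N}\otimes\s{S}^k/p)$. We first show that, for $k\geq 0$, the map $t_e\colon\s{F}_k\to\s{F}_{k+1}$ induces zero on higher cohomology.

Let $\n{V}$ be the open set where $|t_e|\leq|pt_{e'}|\neq 0$ for some $e'$, and let $\iota$ be the inclusion of $\n{U}_{e,1}$. Then $\n{X}=\n{U}_{e,1}\cup\n{V}$. On $\n{V}$ we have $t_e\in p\s{S}$, so the image $\s{J}$ of our map vanishes there. Hence $\s{J}\to\mathrm{R}\iota_*\iota^*\s{J}$ is an isomorphism, as one checks on $\n{U}_{e,1}$ and on $\n{V}$. The map $t_e$ thus factors as
\[
\s{F}_k\to\mathrm{R}\iota_*\iota^*\s{F}_k\to\mathrm{R}\iota_*\iota^*\s{J}=\s{J}\to\s{F}_{k+1}.
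\]
On cohomology it factors through $\HH^i(\n{U}_{e,1},\s{F}_k)$. The section $t_e$ trivializes $\omega$ on $\n{U}_{e,1}$, so this group is zero for $i>0$ by Lemma \ref{LemLocal}.

We now prove by descending induction on $i>0$ that $\HH^i(\n{X},\s{F}_k)=0$ for $k\geq(d+1-i)m$. For $i>d$ this is Proposition \ref{PropBasic}. Let $0<i\leq d$ and $k\geq (d+1-i)m$. The Koszul complex of $t_1,\dots,t_m$ gives an exact sequence
\[
0\to\s{F}_{k-m}\to\cdots\to\s{F}_{k-1}^{\oplus m}\to\s{F}_k\to 0.
\]
By induction, its terms have no cohomology above degree $i$. So the map $\HH^i(\n{X},\s{F}_{k-1})^{\oplus m}\to\HH^i(\n{X},\s{F}_k)$ is surjective. We have just seen that it is zero.
\end{proof}

\subsection*{The negative powers}

We use Bhatt's almost Kodaira vanishing theorem in the following form.

\begin{theo}[Bhatt, see {\cite[Cor. 2.1.2]{LP26}}]\label{TheoBhatt}
Let $\mathfrak{Y}$ be a flat projective $\n{O}_C$-scheme of relative dimension $d$, with an ample line bundle $\mathfrak{L}$. Let $j$ be the inclusion of a smooth open subvariety in $\mathfrak{Y}_C$. Let $\s{M}$ be the invertible $\s{O}^+$-module on $\mathfrak{Y}_C^{\mathrm{ad}}$ defined by $\mathfrak{L}$. Then the \'etale cohomology of $\mathrm{R}j_*\bb{F}_p\otimes\s{M}^{-1}/p$ vanishes below degree $d$.
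\end{theo}

\begin{prop}\label{PropNeg}
For $k\geq 0$ and $i<d$ we have $\HH^i_{\can}(\s{L}^{-k}\otimes\s{S}^{-1}/p)=0$.
\end{prop}

\begin{proof}
The lattice $\s{M}=\s{L}^k\otimes\s{S}$ is generated by finitely many sections $s_v$, each the product of a section of $\s{L}^k$ with some $t_e$. The locus $\n{V}_v$ where $s_v$ generates $\s{M}$ is a rational subset of $\n{U}_{e,0}$. So for $n\gg 0$ the $\n{V}_v$ come from an affinoid cover of $\n{X}_n$. After increasing $n$, we can choose sections $s_w^{(v)}$ of $\omega^{k+1}$ of level $n$ over $\n{V}_v$ such that $|s_w^{(v)}-s_w|\leq|ps_v|$.

These are the data required by \cite[Lem. II.1.1]{Sch15}. That lemma produces a flat projective model of $X_n$, with an ample line bundle generated on the $v$-th chart by $s_v^{(v)}$. This line bundle pulls back to $\s{M}$. We apply Theorem \ref{TheoBhatt} for all large $n$, and pass to the limit using \cite[Cor. 7.18]{Sch12}.
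\end{proof}

\subsection*{Change of lattice}

\begin{lem}\label{LemChange}
Fix $k\in\bb{Z}$, $i\geq 0$ and $?\in\{\cusp,\can\}$. Suppose that there is an integer $c$ with the following property: for each large power $q$ of $p$ there is a lattice $\s{M}_q$ such that
\[
p^c\s{L}^{kq}\subset\s{M}_q\subset p^{-c}\s{L}^{kq}\quad\text{and}\quad\HH^i_?(\s{M}_q/p)=0.
\]
Then $\HH^i_?(\s{L}^k/p)=0$.
\end{lem}

\begin{proof}
\'Etale locally we can write $\s{M}_q=f^q\s{L}^{kq}$ with $f\in\s{O}^\times$. The lattices $f\s{L}^k$ glue to a lattice $\s{N}$ with $\s{N}^q=\s{M}_q$. The $q$-th power map identifies $\s{N}/p^{1/q}$ with $\s{M}_q/p$. Hence $\HH^i_?(\s{N}/p^{1/q})=0$, and so $\HH^i_?(\s{N}/p)=0$ by d\'evissage.

Multiplication by $p^{2c/q}$ on $\s{L}^k$ factors through $\s{N}$. Thus $p^{2c/q}$ kills $\HH^i_?(\s{L}^k/p)$ for every large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoLine}]
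For the first assertion, use Lemma \ref{LemChange} and Proposition \ref{PropPos} with $\s{M}_q=\s{L}^{kq-dm}\otimes\s{S}^{dm}$. For the second, use the lemma for $-k$ and Proposition \ref{PropNeg} with $\s{M}_q=\s{L}^{1-kq}\otimes\s{S}^{-1}$.
\end{proof}

\section{Frobenius amplitude on the flag variety}\label{SecFlag}

\subsection*{The resolution of the diagonal}

The next lemma is an abstract form of the regularity arguments of Arapura and Totaro; cf. \cite[\S\S 3 and 5]{Tot13}.

\begin{lem}\label{LemDiag}
Let $k$ be $\bb{F}_p$ or $\bb{Q}_p$, and let $A$ be an ample line bundle on $\Fl_k$. Let $\n{A}$ be a class of perfect complexes on $\Fl_k$ which is stable under isomorphisms, extensions and the shift $[1]$. Assume that $\n{A}$ contains $A^n$ for all $n>0$, and $V[d]$ for all vector bundles $V$. Let $E$ be a vector bundle and $t\geq 0$ an integer such that
\[
\HH^i(\Fl_k,E\otimes A^{-d-1-j})=0\quad\text{for }0\leq j<d\text{ and }i>t+j.
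\]
Then $E[t]\in\n{A}$.
\end{lem}

\begin{proof}
The bundle $A$ is very ample and its section ring is Koszul \cite[Theo. 3.5.3]{BK05}. By \cite[\S 2]{Tot13}, there are then vector bundles $\n{R}_j$, finite dimensional vector spaces $B_j$, and exact sequences
\begin{gather*}
0\to\n{R}_{j+1}\otimes A^{-1}\to B_{j+1}\otimes A^{-1}\to\n{R}_j\to 0,\\
\cdots\to A^{-1}\boxtimes\n{R}_1\to\s{O}\boxtimes\n{R}_0\to\s{O}_\Delta\to 0.
\end{gather*}
The first shows that $\n{R}_j\otimes A^{d+1}$ is an iterated extension of copies of $A^{d-l}[l]$, for $0\leq l<d$, and of $\n{R}_{j+d}\otimes A[d]$. Hence it lies in $\n{A}$.

Twist the second sequence by $A^{-d-1}\boxtimes A^{d+1}$, which does not change $\s{O}_\Delta$, and let $\n{N}$ be its $2d$-th syzygy. Apply $\mathrm{R}pr_{2*}(pr_1^*E\otimes-)$. We find that $E$ is an iterated extension of the complexes
\[
\RG(\Fl_k,E\otimes A^{-d-1-j})\otimes\n{R}_j\otimes A^{d+1}[j],\qquad 0\leq j<2d,
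\]
and of $\mathrm{R}pr_{2*}(pr_1^*E\otimes\n{N})[2d]$. The former lie in $\n{A}[-t]$: for $j<d$ this is the hypothesis, and for $j\geq d$ it holds because $\dim\Fl_k=d$. The latter is represented by a bounded complex of vector bundles in degrees $\leq-d$, so it lies in $\n{A}$.
\end{proof}

\subsection*{The role of the canonical bundle}

The variety $\Flb$ is globally $F$-regular \cite{LRT06}. This means that, for every effective divisor $D$, the map $\s{O}\to\Fr^r_*\s{O}(D)$ splits for all $r\gg 0$. We keep the notation $\n{K}$ and $\tau$ for their reductions mod $p$.

\begin{lem}\label{LemFreg}
Let $L$ be a line bundle on $\Flb$. The following holds for all large $q=p^r$.
\begin{enumerate}
\item Every class in $\HH^d(\Flb,L^{-1})$ has the form $u\cdot\Fr^{r*}\tau$, with $u\in\HH^0(\Flb,\n{K}^{-q}\otimes L^{-1})$.
\item If $\n{K}\otimes L$ is ample, then $\Fr^r_*L^{-1}$ is a quotient of a finite sum of copies of $\n{K}$.
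\end{enumerate}
\end{lem}

\begin{proof}
(1) The Serre dual of the map $u\mapsto u\cdot\Fr^{r*}\tau$ is
\[
\HH^0(\Flb,\n{K}\otimes L)\to\HH^d(\Flb,\n{K}^{q+1}\otimes L),\qquad s\mapsto s\cdot\Fr^{r*}\tau .
\]
We must show that it is injective. The source is a finite set, so we may treat each $s\neq 0$ separately. Let $D$ be the divisor of $s$. For large $r$, the map $\n{K}\to\n{K}\otimes\Fr^r_*\s{O}(D)$ splits. On $\HH^d$ it sends $\tau$ to $s\cdot\Fr^{r*}\tau$, which is therefore non-zero.

(2) Put $M=\n{K}^{-q}\otimes L^{-1}$. We must show that $\Fr^r_*M$ is globally generated. By homogeneity it suffices to check this at the origin of the big cell $\bb{G}_a^d$, with coordinates $x_1,\dots,x_d$. We trivialize line bundles on the big cell by translation invariant sections. Then $\HH^0(\Flb,M)$ becomes a subspace of $\bb{F}_p[x]$ which is stable under the divided derivatives $\partial^{(a)}$, and the fiber of $\Fr^r_*M$ at the origin is $\bb{F}_p[x]/(x_1^q,\dots,x_d^q)$.

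Let $D$ be the divisor of the highest weight section of $\n{K}\otimes L$. This section is invariant and has no zero on the big cell. By duality for Frobenius \cite[\S 1.3]{BK05},
\[
\Hom(\Fr^r_*\s{O}(D),\s{O})=\HH^0(\Flb,\n{K}^{1-q}(-D))=\HH^0(\Flb,M).
\]
A splitting of $\s{O}\to\Fr^r_*\s{O}(D)$ corresponds to a polynomial $f$ in which $(x_1\cdots x_d)^{q-1}$ has coefficient $1$. Let $0\leq a_i<q$. Modulo the $x_i^q$, the polynomial $\partial^{(a)}f$ is the sum of $\pm\prod x_i^{q-1-a_i}$ and of monomials of lower degree. These polynomials span the fiber.
\end{proof}

\begin{remark}
The proof of (2) adapts a known argument for the global generation of $\Fr_*\n{K}^{1-p}$; see \cite[\S 3]{CO26}.
\end{remark}

\begin{prop}\label{PropAmp}
Let $E$ be a non-zero vector bundle on $\Flb$. Then $\phi(E)$ is the largest $i$ such that $\HH^i(\Flb,\Fr^{r*}E\otimes\n{K})\neq 0$ for some $r\geq 0$.
\end{prop}

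\begin{proof}
Let $t=\phi(E)$. Since $\Flb$ is Frobenius split, $\n{K}$ is a direct summand of $\Fr_*\n{K}$. So if $\HH^i(\Flb,\Fr^{r*}E\otimes\n{K})$ is non-zero for one $r$, it is non-zero for all larger $r$. In that case $i\leq t$.

Conversely, call a coherent sheaf $\n{G}$ \emph{visible} if $\HH^t(\Flb,\Fr^{n*}E\otimes\n{G})\neq 0$ for infinitely many $n$. Visible sheaves exist, by the minimality of $t$ if $t>0$, and by taking a skyscraper if $t=0$. By the definition of $t$, a surjection of coherent sheaves induces a surjection on these groups for $n\gg 0$. So a sheaf with a visible quotient is visible.

It follows that $L^{-1}$ is visible for some line bundle $L$ with $\n{K}\otimes L$ ample. By the projection formula, $\Fr^r_*L^{-1}$ is visible for all $r$. By Lemma \ref{LemFreg} (2), $\n{K}$ is visible.
\end{proof}

\subsection*{Homogeneous bundles}

Consider the convex set
\[
Z=\Big\{-\sum_{\beta\in\Phi_n}c_\beta\beta\ :\ 0\leq c_\beta\leq 1\Big\}.
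\]
For $\alpha,\beta\in\Phi_n$ the sum $\alpha+\beta$ is not a root, so $\langle\beta,\alpha^\vee\rangle\geq 0$. Moreover, the vertices of $\rho+Z$ are weights of the irreducible representation of highest weight $\rho$ in characteristic $0$. Hence every $\nu\in Z$ satisfies
\begin{equation}\label{eqZ}
\begin{aligned}
\langle\nu,\alpha^\vee\rangle&\geq-\langle 2\rho_n,\alpha^\vee\rangle&&\text{for }\alpha\in\Phi_n,\\
|\langle\nu+\rho,\alpha^\vee\rangle|&\leq h-1&&\text{for all roots }\alpha.
\end{aligned}
\end{equation}

The following lemma uses the classical filtration of Frobenius pushforwards by composition factors; cf. \cite[Ch. II.9]{Jan03}.

\begin{lem}\label{LemZono}
For every $r\geq 0$, the bundle $\Fr^r_*\n{K}$ has a finite filtration with graded pieces $\n{W}(S)$, where the $S$ are simple $\mathbf{M}_{\bb{F}_p}$-modules all of whose weights lie in $Z$.
\end{lem}

\begin{proof}
We work over $\bb{F}_p$. Let $q=p^r$ and let $\mathbf{G}_r$ be the $r$-th Frobenius kernel. The map $\Fr^r$ is identified with $\mathbf{G}/\mathbf{P}\to\mathbf{G}/\mathbf{G}_r\mathbf{P}$. So $\Fr^r_*\n{K}$ is the bundle attached to a $\mathbf{G}_r\mathbf{P}$-module, namely its fiber at the origin. This fiber has the basis $x^a\,dx_1\wedge\cdots\wedge dx_d$, with $0\leq a_i<q$. Its weights therefore lie in $qZ$.

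Every simple $\mathbf{G}_r$-module extends to a simple $\mathbf{G}$-module $V$ \cite[II.3.15]{Jan03}. Looking at $\mathbf{G}_r$-socles, we see that a simple $\mathbf{G}_r\mathbf{P}$-module is the tensor product of such a $V$ with the $r$-th Frobenius twist of a simple $\mathbf{M}$-module $S$. The associated bundle is $\n{W}(S)^{\oplus\dim V}$.

Take a composition factor of the fiber. Let $\nu$ be a weight of $S$ and $\lambda$ a weight of $V$. Then $q\nu+w\lambda\in qZ$ for all $w$ in the Weyl group. As $\mathbf{G}$ is semisimple, the average of the $w\lambda$ is zero. Hence $\nu\in Z$.
\end{proof}

\begin{prop}\label{PropSmall}
Assume that $p\geq h-1+\|\kappa\|$, or that $p\geq h-1$ and $b(\kappa)=0$. Then $\phi(\n{W}_\kappa/p)\leq b(\kappa)$.
\end{prop}

\begin{proof}
We work over $\bb{F}_p$. By Proposition \ref{PropAmp} and the projection formula, it is enough to show that $\n{W}(\nabla(\kappa)\otimes S)$ has no cohomology above degree $b(\kappa)$, for $S$ as in Lemma \ref{LemZono}.

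By \eqref{eqZ}, the highest weight of $S$ lies in the closure of the bottom alcove of $\mathbf{M}$. So $S$ is a dual Weyl module \cite[II.5.6]{Jan03}. Hence $\nabla(\kappa)\otimes S$ has a filtration by dual Weyl modules $\nabla(\eta)$ \cite[II.4.21]{Jan03}. If $\nabla(\eta)$ occurs, the Weyl module of highest weight $\eta$ maps non-trivially to $\nabla(\kappa)\otimes S$. By the tensor identity and Frobenius reciprocity, it then has a non-zero map to $\kappa\otimes S$ which is equivariant for the negative Borel subgroup. The Weyl module is generated under this subgroup by its highest weight vector. Thus $\eta=\kappa+\nu$ with $\nu$ a weight of $S$, and \eqref{eqZ} gives
\[
\#\{\alpha>0:\langle\eta+\rho,\alpha^\vee\rangle<0\}\leq b(\kappa).
\]

In the first case, \eqref{eqZ} also gives $|\langle\eta+\rho,\alpha^\vee\rangle|\leq p$ for all roots $\alpha$. Bott's theorem holds in characteristic $p$ for such weights \cite[II.5.5]{Jan03}. So $\n{W}_\eta$ has no cohomology above degree $b(\kappa)$. In the second case $\eta+\rho$ is dominant, and $\n{W}_\eta$ has no higher cohomology by Kempf's theorem and \cite[II.5.4]{Jan03}.
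\end{proof}

Let $w_{\mathbf{M}}$ be the longest element of the Weyl group of $\mathbf{M}$, and put $\kappa^*=-w_{\mathbf{M}}\kappa$. The element $w_{\mathbf{M}}$ permutes $\Phi_n$, and $\rho-2\rho_n=-w_{\mathbf{M}}\rho$. Therefore
\begin{equation}\label{eqDual}
b(\kappa^*)=d-a(\kappa),\qquad\|\kappa^*\|=\|\kappa\|.
\end{equation}
The dual of $\n{W}_\kappa$ is $\n{W}_{\kappa^*}$ over $\bb{Q}_p$. The same holds mod $p$ if $p\geq h-1+\|\kappa\|$, since $\nabla(\kappa)/p$ is then simple.

\section{Cohomology of automorphic sheaves}\label{SecMain}

\subsection*{The vanishing theorem}

\begin{prop}\label{PropVan}
Let $E$ be a vector bundle on $\Flb$. Then $\HH^i_{\cusp}(\n{X},E)=0$ for $i>\phi(E)$, and $\HH^i_{\can}(\n{X},E^\vee)=0$ for $i<d-\phi(E)$.
\end{prop}

\begin{proof}
Let $\n{A}$ be the class of perfect complexes $V$ on $\Flb$ such that
\[
\RG_{\cusp}(\n{X},V)\in\mathrm{D}^{\leq 0}\quad\text{and}\quad\RG_{\can}(\n{X},V^\vee)\in\mathrm{D}^{\geq d}.
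\]
By Proposition \ref{PropBasic} and Theorem \ref{TheoLine}, it satisfies the assumptions of Lemma \ref{LemDiag} with $A=\s{O}(1)$. Put $t=\phi(E)$. For $r\gg 0$ the lemma applies to $\Fr^{r*}E$, so $(\Fr^{r*}E)[t]\in\n{A}$. By Lemma \ref{LemFrob} (2), $E[t]\in\n{A}$.
\end{proof}

By Nakayama's lemma, a vector bundle on $\Fl$ and its reductions mod $p^s$ satisfy the same bounds as its special fiber. In particular, every ample line bundle $A$ on $\Fl$ satisfies
\begin{equation}\label{eqAmple}
\RG_{\cusp}(\n{X},A)\in\mathrm{D}^{\leq 0},\qquad\RG_{\can}(\n{X},A^{-1})\in\mathrm{D}^{\geq d}.
\end{equation}
By Lemma \ref{LemFrob} (1) this also holds mod $p^{1/q}$, for any power $q$ of $p$.

\subsection*{Comparison with completed cohomology}

\begin{prop}\label{PropTau}
The cup products
\[
\tau\colon\HH^0_{\cusp}(\n{X},\n{K}^{-1})\to\HH^d_{\cusp}(\n{X},\s{O}),\qquad\tau\colon\HH^0_{\can}(\n{X},\s{O})\to\HH^d_{\can}(\n{X},\n{K})
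\]
are surjective and injective respectively. The same holds for the reductions of these bundles mod $p$.
\end{prop}

\begin{proof}
We begin on $\Flb$. Choose a positive power $A$ of $\s{O}(1)$ having $d+1$ sections without common zero, and put $L=A^{d+1}$. Their Koszul complex
\[
0\to\s{O}\to A^{\oplus(d+1)}\to\cdots\to(A^d)^{\oplus(d+1)}\to L\to 0
\]
defines a class $\eta\in\HH^d(\Flb,L^{-1})$. The cup product with $\eta$ is a composition of $d$ connecting maps. The middle terms have no higher cuspidal cohomology, so
\[
\eta\colon\HH^0_{\cusp}(\n{X},L)\to\HH^d_{\cusp}(\n{X},\s{O}/p)
\]
is surjective. After twisting by $L^{-1}$, the middle terms have no $\HH^i_{\can}$ for $i<d$. So
\[
\eta\colon\HH^0_{\can}(\n{X},\s{O}/p)\to\HH^d_{\can}(\n{X},L^{-1})
\]
is injective.

By Lemma \ref{LemFreg} (1), we can write $\eta=u\cdot\Fr^{r*}\tau$. Put $q=p^r$. The first map above is the composition of $u\colon L\to\n{K}^{-q}$ with
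\[
\Fr^{r*}\tau\colon\HH^0_{\cusp}(\n{X},\n{K}^{-q}/p)\to\HH^d_{\cusp}(\n{X},\s{O}/p),
\]
which is therefore surjective. In the same way,
\[
\Fr^{r*}\tau\colon\HH^0_{\can}(\n{X},\s{O}/p)\to\HH^d_{\can}(\n{X},\n{K}^q/p)
\]
is injective. By Lemma \ref{LemFrob} (1), the proposition holds mod $p^{1/q}$.

The bundle $\n{K}^{-1}$ is ample. By \eqref{eqAmple}, Proposition \ref{PropBasic} and what we have just shown, the cone of
\[
\tau\colon\RG_{\cusp}(\n{X},\n{K}^{-1})\to\RG_{\cusp}(\n{X},\s{O})[d]
\]
lies in $\mathrm{D}^{<0}$ after reduction mod $p^{1/q}$. Likewise, the fiber of
\[
\tau\colon\RG_{\can}(\n{X},\s{O})\to\RG_{\can}(\n{X},\n{K})[d]
\]
lies in $\mathrm{D}^{>0}$ after reduction mod $p^{1/q}$. By Nakayama's lemma both statements hold integrally and mod $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoC}]
Part (1) follows from Propositions \ref{PropTau} and \ref{PropBasic}.

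For (2), we take all bundles over $k$. By Serre duality, $\HH^i(\Fl_k,E\otimes\n{K})$ is dual to $\HH^{d-i}(\Fl_k,E^\vee)$. The cup product with classes of the latter group defines the second arrow in
\begin{multline*}
\HH^i(\Fl_k,E\otimes\n{K})\otimes_k\HH^0_{\cusp}(\n{X},\n{K}^{-1})\xrightarrow{\ \cup\ }\HH^i_{\cusp}(\n{X},E)\\
\longrightarrow\HH^i(\Fl_k,E\otimes\n{K})\otimes_k\HH^d_{\cusp}(\n{X},\s{O}).
\end{multline*}
The composition is $\pm 1\otimes\tau$. It is surjective by Proposition \ref{PropTau}, and hence so is the second arrow. Similarly, the composition
\[
\HH^i(\Fl_k,E)\otimes_k\HH^0_{\can}(\n{X},\s{O})\to\HH^i_{\can}(\n{X},E)\to\HH^i(\Fl_k,E)\otimes_k\HH^d_{\can}(\n{X},\n{K})
\]
is $\pm 1\otimes\tau$. It is injective, and hence so is its first arrow.

All these maps are cup products with classes pulled back along $\pi$. They therefore commute with the Hecke operators away from $p$.
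\end{proof}

\subsection*{The exact range of degrees}

\begin{proof}[Proof of Theorem \ref{TheoA}]
The vanishing statements are Proposition \ref{PropVan}.

Suppose that $\RG_{\cusp}(\n{X},E)\in\mathrm{D}^{\leq t}$. By Lemma \ref{LemFrob} the same holds for every $\Fr^{r*}E$. Since $\widetilde{\HH}^d_c/p\neq 0$, the surjection of Theorem \ref{TheoC} (2) shows that $\HH^i(\Flb,\Fr^{r*}E\otimes\n{K})=0$ for $i>t$ and all $r$. Proposition \ref{PropAmp} gives $\phi(E)\leq t$. This proves (1).

By Serre duality and Proposition \ref{PropAmp}, the number $d-\phi(E^\vee)$ is the smallest $i$ such that $\HH^i(\Flb,\Fr^{r*}E)\neq 0$ for some $r$. The direct limit of these groups is the cohomology of $E$ on the perfection, and the transition maps are injective because $\Flb$ is Frobenius split. So the two numbers in (2) agree.

Finally, suppose that $\RG_{\can}(\n{X},E)\in\mathrm{D}^{\geq t}$. Lemma \ref{LemFrob} and the injection of Theorem \ref{TheoC} (2) show that $\HH^i(\Flb,\Fr^{r*}E)=0$ for $i<t$ and all $r$. Hence $t\leq d-\phi(E^\vee)$.
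\end{proof}

\subsection*{The Borel--Weil--Bott theorem}

\begin{proof}[Proof of Theorem \ref{TheoB}]
For (1), apply Propositions \ref{PropSmall} and \ref{PropVan} to $\kappa$ and to $\kappa^*$, and use \eqref{eqDual} and Nakayama's lemma.

We prove (2). Let $\n{A}$ be the class of generic fibers of those perfect complexes $V$ on $\Fl$ for which the groups
\[
\HH^i_{\cusp}(\n{X},V)\ \ (i>0),\qquad\HH^i_{\can}(\n{X},V^\vee)\ \ (i<d)
\]
are killed by a power of $p$ independent of $K^p$. The scheme $\Fl$ is regular. So every perfect complex on the generic fiber extends to $\Fl$, and every morphism extends after multiplication by a power of $p$. The condition is therefore independent of the chosen model $V$, and $\n{A}$ is stable under extensions.

Let $\varpi$ be the sum of the fundamental weights attached to the simple roots in $\Phi_n$. The line bundle $A=\n{W}_\varpi$ is ample, and $\langle\varpi,\alpha^\vee\rangle\in\{1,2\}$ for $\alpha\in\Phi_n$. By \eqref{eqAmple} and Proposition \ref{PropBasic}, Lemma \ref{LemDiag} applies to $\n{A}$ and $A$. The hypotheses of (2) are stable under $\kappa\mapsto\kappa^*$. In view of \eqref{eqDual}, it is thus enough to show that $\n{W}_\kappa[b(\kappa)]\in\n{A}$. By Bott's theorem over $\bb{Q}_p$, this reduces to the inequalities
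\begin{equation}\label{eqCount}
\#\{\alpha\in\Phi_n:\langle\kappa+\rho-(d+1+j)\varpi,\alpha^\vee\rangle<0\}\leq b(\kappa)+j,\qquad 0\leq j<d.
\end{equation}

Suppose first that $|\langle\kappa,\alpha^\vee\rangle|\geq 4d$ on $\Phi_n$. A root counted on the left of \eqref{eqCount} satisfies $\langle\kappa,\alpha^\vee\rangle<4d$, and hence $\langle\kappa,\alpha^\vee\rangle<0$. As $\rho-2\rho_n=-w_{\mathbf{M}}\rho$ is negative on $\Phi_n$, this root is counted by $b(\kappa)$.

Suppose next that $\Fl$ is a projective space. Then $2\rho_n=(d+1)\varpi$, and $\langle\varpi,\alpha^\vee\rangle=1$ on $\Phi_n$. The integers $\langle\kappa+\rho-2\rho_n,\alpha^\vee\rangle$, for $\alpha\in\Phi_n$, are pairwise distinct. At most $j$ of them lie in $[0,j)$, which gives \eqref{eqCount}.

For (3), Bott's theorem shows that, under the respective regularity assumptions, $\n{W}_\kappa\otimes\n{K}$ has non-zero cohomology over $\bb{Q}_p$ in degree $b(\kappa)$, and $\n{W}_\kappa$ in degree $a(\kappa)$. We conclude by Theorem \ref{TheoC} (2) and Proposition \ref{PropBasic} (3).
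\end{proof}

We finish by showing that the failure of Bott's theorem in characteristic $p$ produces torsion at infinite level.

\begin{exam}\label{ExTorsion}
Take a Picard modular surface, so that $\Fl=\bb{P}^2$. Let $Q$ be the universal quotient bundle of rank $2$, let $q\geq 10$ be a power of $p$, and put
\[
\n{W}_\kappa=\mathrm{Sym}^{2q-2}Q\otimes(\det Q)^{-q}.
\]
The two numbers $\langle\kappa,\alpha^\vee\rangle$, for $\alpha\in\Phi_n$, are $-q$ and $q-2$. So $a(\kappa)=b(\kappa)=1$, and $\HH^2_{\cusp}(\n{X},\n{W}_\kappa)$ is torsion by Theorem \ref{TheoB} (2).

Modulo $p$, the quotient of $\mathrm{Sym}^{2q-2}Q$ by the multiples of $q$-th powers is $(\det Q)^{q-1}$. Hence $\n{W}_\kappa/p$ surjects onto $(\det Q)^{-1}$, and $\HH^2(\Flb,\n{W}_\kappa\otimes\n{K})\neq 0$. By Theorem \ref{TheoC}, the module
\[
\HH^2_{\cusp}(\n{X},\n{W}_\kappa)/p=\HH^2_{\cusp}(\n{X},\n{W}_\kappa/p)
\]
surjects onto $\widetilde{\HH}^2_c\otimes\n{O}_C/p$. In particular, the torsion module $\HH^2_{\cusp}(\n{X},\n{W}_\kappa)$ is non-zero, although $\kappa$ can be taken arbitrarily far from the walls.
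\end{exam}

\end{document}
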